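\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\title{Critical temperature and free energy\\ of the Ising model on hyperbolic tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the critical temperature of the Ising model on every regular tiling of the hyperbolic plane: $\sinh 2\beta_c$ is the effective resistance between the two lifts of a vertex, in the double cover of the tiling branched at an adjacent face. We also obtain hyperbolic counterparts of the formulas of Onsager and Yang, and prove that the two-point function is comparable to a random walk Green function. These results hold as long as the two-point function is a bounded operator on $\ell^2$, a range of temperatures containing the critical point in its interior. On an arbitrary periodic hyperbolic tiling, critical couplings are put in explicit bijection with periodic Laplacians on the same graph, taken up to a multiplicative constant.
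\end{abstract}

\section{Introduction}

We compute the critical temperature and the free energy of the ferromagnetic Ising model on regular tilings of the hyperbolic plane, in terms of simple random walk on the same tiling. This is a hyperbolic version of the solution of Onsager and Yang \cite{Onsager,Yang}. It rests on a correspondence of matrix-tree type between Ising models and massive Laplacians, under which the critical point is the point where the mass vanishes. Section \ref{sec:11} contains the statements and Section \ref{sec:12} the plan of the proofs. The origin of the question and earlier work are discussed in Section \ref{sec:13}.

\subsection{Statement of main results}\label{sec:11}

Let $p,q\geq3$ satisfy $\frac1p+\frac1q<\frac12$. Let $G=(V,E)$ be the graph of the \emph{regular tiling} $\{p,q\}$, whose faces are $p$-gons and whose vertices have degree $q$. Denote by $\av{\cdot}_\beta$ the \emph{free state} of the Ising model on $G$. It is the limit, along finite subgraphs, of the measures giving $\sigma\in\{\pm1\}^V$ a weight $\exp(\beta\sum_{vw\in E}\sigma_v\sigma_w)$. The \emph{critical inverse temperature} is:
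$$
\beta_c=\sup\Bigl\{\beta:\ \sum_{v\in V}\av{\sigma_u\sigma_v}_\beta<\infty\Bigr\}.
$$
Since $G$ is transitive, the spontaneous magnetization is zero for $\beta<\beta_c$ and positive for $\beta>\beta_c$ \cite{ABF,DT}.

Let $A$ be the adjacency operator of $G$ on $\ell^2(V)$. The graph is non-amenable, so that $\|A\|<q$. Fix a face $f$ and a vertex $u$ of $f$. The \emph{twisted} operator $A^f$ is obtained from $A$ by changing the sign of the edges crossed by a simple dual path from $f$ to infinity. For $\lambda>\|A\|$, define:
\begin{equation*}
R(\lambda)=2(\lambda-A^f)^{-1}(u,u)=2\sum_{k\geq0}\frac{N_k^{\rm even}-N_k^{\rm odd}}{\lambda^{k+1}},
\qquad
m(\lambda)=\exp\Bigl(-\sum_{k\geq1}\frac{W_k}{k\lambda^k}\Bigr).
\end{equation*}
Here $N_k^{\rm even}$ and $N_k^{\rm odd}$ count closed walks of length $k$ from $u$, according to the parity of their winding number around $f$. The integer $W_k$ counts closed walks of length $k$, from any starting vertex, whose winding number around $f$ is odd.

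Our main theorem is the following.

\begin{thm}[Critical temperature]\label{thm:main}
On the hyperbolic tiling $\{p,q\}$,
$$
\sinh 2\beta_c=R(q).
$$
Equivalently, $\sinh2\beta_c$ is the wired effective resistance, for unit conductances, between the two lifts of $u$ in the double cover of $G$ branched at $f$.
\end{thm}

\textsc{Example}. The formula is also correct in the two classical limiting cases. On the $q$-regular tree ($p=\infty$) no walk winds, and $R(q)=\frac{2(q-1)}{q(q-2)}$. This is the Bethe value $\tanh\beta_c=\frac1{q-1}$. On the square lattice, Kenyon and Wilson \cite{KW} find that the twisted Green function at $u$ is $\frac12$. This gives Onsager's value $\sinh2\beta_c=1$.

The \emph{free energy} per vertex of the free state is:
$$
\F(\beta)=\log2+\frac q2\int_0^\beta\av{\sigma_u\sigma_{u'}}_b\,db,\qquad uu'\in E.
$$
For $\beta\leq\beta_c$, it is also the limit of $|V|^{-1}\log Z$ along $\{p,q\}$ tilings of closed surfaces whose injectivity radius tends to infinity, because the Gibbs state is unique for $b<\beta_c$. We write $\beta^*$ for the dual parameter, defined by $\sinh2\beta\sinh2\beta^*=1$.

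\begin{thm}[Free energy, magnetization and correlations]\label{thm:solution}
The equation
$$\sinh2\beta=R(\lambda)$$
defines a decreasing analytic bijection $\lambda\mapsto\beta$ from $(\|A\|,\infty)$ onto an interval $(0,\beta_2)$, with $\beta_2>\beta_c$. When $\lambda$ and $\beta$ are so related, the following hold.
\begin{enumerate}
\item There is a constant $C=C(\lambda)$ such that, for all vertices $v,w$:
$$C^{-1}(\lambda-A)^{-1}(v,w)\leq\av{\sigma_v\sigma_w}_\beta\leq C(\lambda-A)^{-1}(v,w).$$
\item The spontaneous magnetization of the dual tiling $\{q,p\}$ at $\beta^*$ is equal to $m(\lambda)$.
\item The free energy is equal to:
$$
\F(\beta)=\frac12\log(2\sinh2\beta)+\frac12\bigl[\log(\lambda-A)\bigr](u,u)+\Bigl(\frac q2-\frac qp-1\Bigr)\log m(\lambda).
$$
\end{enumerate}
Moreover, $(0,\beta_2)$ is exactly the set of $\beta>0$ for which the matrix $(\av{\sigma_v\sigma_w}_\beta)$ is a bounded operator on $\ell^2(V)$.
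\end{thm}

\begin{rem}$\,$
\begin{itemize}
\item The coefficient of $\log m(\lambda)$ is minus the Euler characteristic per vertex. It is zero for Euclidean tilings, and the first two terms then have the form of Onsager's formula.
\item By Point 1 with $\lambda=q$, the critical two-point function is comparable to the Green function of simple random walk.
\item The formulas are series in numbers of walks, converging at a geometric rate. We do not sum them in terms of classical functions.
\item Theorem \ref{thm:solution} does not cover the free state for $\beta\geq\beta_2$. In particular, it does not describe the way the spontaneous magnetization vanishes.
\end{itemize}
\end{rem}

Hyperbolic tilings have a second transition point $\beta_u$, above which the free random-cluster measure of the Ising model has a unique infinite cluster. By \cite[Section 3]{HJL}, it is the dual of the critical point of the dual tiling. Theorem \ref{thm:main} thus yields:

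\begin{cor}
On the tiling $\{p,q\}$, one has $\sinh2\beta_u=1/R^*(p)$, where $R^*$ is the function $R$ of the tiling $\{q,p\}$.
\end{cor}

We now drop the assumption of regularity. A \emph{periodic tiling} is a simple connected graph $G$, embedded in the hyperbolic plane in a locally finite way, whose faces are discs bounded by cycles, and which is invariant under a discrete cocompact group of isometries $\Gamma$. \emph{Periodic} means $\Gamma$-invariant. Periodic couplings $J=(J_e)$, $J_e>0$, are \emph{subcritical} if $\sum_v\av{\sigma_u\sigma_v}_J<\infty$ in the free state. They are \emph{critical} if $tJ$ is subcritical for all $t<1$, and for no $t>1$.

\begin{defi}\label{def:Phi}
An operator $L$ on $\ell^2(V)$ is \emph{admissible} if $L\geq\delta$ for some $\delta>0$, and if it has the form:
$$
(L\varphi)(v)=d_v\varphi(v)-\sum_{e=vw}c_e\varphi(w),\qquad c_e>0.
$$
The operators $L$ and $DLD$, with $D$ positive and diagonal, are \emph{gauge equivalent}; on a periodic tiling, $D$ is taken to be periodic. For a face $f$, let $L^f$ be obtained by changing the sign of $c_e$ along a simple dual path from $f$ to infinity. For a vertex $u$ of $f$, set $R(f,u)=2(L^f)^{-1}(u,u)$. The couplings $J=\Phi(L)$ are defined by:
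\begin{equation}\label{eq:Phi}
\sinh2J_e=c_e\sqrt{R(f,u)\,R(f',u')},
\end{equation}
where $u,u'$ are the ends of the edge $e$, and $f,f'$ are its two faces. We will see that the right-hand side does not depend on the labeling.
\end{defi}

If $d_v\geq\sum_{e\ni v}c_e$ for all $v$, we call $L$ a \emph{Laplacian}. It is \emph{massless} if equality holds at every vertex, and \emph{massive} otherwise. A periodic tiling is quasi-isometric to the hyperbolic plane, hence non-amenable, so that all periodic Laplacians are admissible \cite[Chapter 6]{LP}.

\begin{thm}[Critical surface of a periodic tiling]\label{thm:periodic}
Let $J$ be periodic couplings on a periodic tiling. Then $J$ is subcritical if and only if $J=\Phi(L)$ for a periodic massive Laplacian $L$, and $J$ is critical if and only if $J=\Phi(L)$ for a periodic massless Laplacian $L$. The Laplacian is unique up to gauge equivalence, and in the critical case up to a multiplicative constant. In both cases, $\av{\sigma_v\sigma_w}_J/L^{-1}(v,w)$ is bounded above and below by positive constants.
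\end{thm}

\subsection{Outline of the paper}\label{sec:12}

\begin{itemize}
\item \underline{Section \ref{sec:2}} sets up the tools on finite planar graphs. From a quadratic identity between correlations (Section \ref{sec:22}), we construct an admissible operator attached to the Ising model (Section \ref{sec:23}). In Section \ref{sec:24} we show that $\Phi$ reverses this construction, and in Section \ref{sec:25} we compute the partition function.
\item \underline{Section \ref{sec:3}} deals with infinite tilings, where boundaries are never negligible. The idea is to restrict the operator to finite domains, rather than the couplings. The couplings so obtained are inhomogeneous, but they increase with the domain, and this identifies the limiting state (Section \ref{sec:31}). The two-point function is estimated in Section \ref{sec:32}. Theorems \ref{thm:periodic} and \ref{thm:main} are proved in Section \ref{sec:33}, and Theorem \ref{thm:solution} in Section \ref{sec:34}.
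\item \underline{Appendix \ref{app}} compares the formulas with published series expansions.
\end{itemize}

\subsection{The question and its background}\label{sec:13}

Our starting point is the paper \cite{dT12} of de Tili\`ere. The question behind it is how two copies of a critical Ising model turn into spanning forests of the same graph. Criticality appears there as the vanishing of the row sums of a skew-symmetric matrix, and the forests obtained may have negative weights. For $Z$-invariant couplings on isoradial graphs, identities with positive weights were later proved by de Tili\`ere, and by Boutillier, de Tili\`ere and Raschel \cite{dT16,BdTR,dT21}. On the square lattice, the equality of the Ising correlation length with that of a massive random walk was observed by Messikh and proved by Beffara and Duminil-Copin \cite{BDC}. In these results, the conductances are explicit local functions of the couplings. Here the dependence is non-local. The conductances remain positive, and by Theorem \ref{thm:periodic} vanishing row sums are again the exact criterion for criticality.

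For doubly periodic graphs of the Euclidean plane, the critical temperature was determined by Li \cite{Li} and by Cimasoni and Duminil-Copin \cite{CDC}. Theorem \ref{thm:periodic} answers the same question in the hyperbolic plane, where their main tool, the Fourier transform, is not available.

The Ising model on hyperbolic tilings has been studied rigorously since the work of Series and Sinai \cite{SS}. The multiplicity of its transitions is the subject of \cite{Wu,HJL}, and continuity of the magnetization at $\beta_c$ is proved in \cite{Hutchcroft}. Lund, Rasetti and Regge \cite{LRR} applied Pfaffian methods to lattices built on the modular group, which is a free product. For the tilings $\{p,q\}$, the value of $\beta_c$ has been estimated by series expansions, corner transfer matrices and simulations \cite{RNO,KGUN,BPR}. We know of no earlier exact expression for any of them.

Several ingredients of the proof are classical. Lemma \ref{lem:quad} is a quadratic relation between the order and disorder variables of Kadanoff and Ceva \cite{KC}, of the kind found by Perk \cite{Perk}. We prove it by a switching argument in the spirit of \cite{GBK,ADTW}. Determinants of twisted Laplacians are studied in \cite{Forman,Kenyon}, and loops with odd winding in \cite{Lawler}. Relations between bosonic and fermionic twist fields in the continuum go back to \cite{SMJ}. We regard Section \ref{sec:2} as preparatory; the contribution of this paper is the theorems of Section \ref{sec:11}.

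\section{From Ising correlations to Laplacians on finite graphs}\label{sec:2}

In this section, $G=(V,E)$ is a finite connected graph embedded in the sphere. One face $o$ is distinguished; it is called the \emph{root} and plays the role of infinity. Up to Proposition \ref{prop:harm}, loops and multiple edges are allowed and the couplings are real numbers. We use the Griffiths and FKG inequalities and Kramers--Wannier duality freely, see \cite{FV}.

\subsection{Graphical expansions and notations}\label{sec:21}

Let $Z=\sum_\sigma\exp(\sum_{e=vw}J_e\sigma_v\sigma_w)$. Write $x_e=\tanh J_e$, and $x^\eta=\prod_{e\in\eta}x_e$ for $\eta\subset E$. Let $\E$ be the set of edge configurations with even degree at every vertex. Let $\E(u,v)$ be the set of those whose degree is odd exactly at $u$ and $v$, with $\E(u,u)=\E$. Then:
$$
\av{\sigma_u\sigma_v}=\frac1{Z_0}\sum_{\eta\in\E(u,v)}x^\eta,\qquad\text{where } Z_0=\sum_{\omega\in\E}x^\omega>0.
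$$
For an edge $e=vw$, one has $1-x_e\sigma_v\sigma_w=(1+x_e\sigma_v\sigma_w)e^{-2J_e\sigma_v\sigma_w}$, and therefore:
\begin{equation}\label{eq:flip}
\frac1{Z_0}\sum_{\eta\in\E(u,v)}x^\eta(-1)^{\mathbf 1_{e\in\eta}}=\cosh(2J_e)\av{\sigma_u\sigma_v}-\sinh(2J_e)\av{\sigma_u\sigma_w}.
\end{equation}
A configuration $\omega\in\E$ defines signs $(\mu_f)$ on faces, up to a global flip, which differ exactly across the edges of $\omega$. We denote by $\av{\cdot}^*$ the average of even functions of $\mu$ with weights $x^\omega/Z_0$. For positive couplings, this is the Ising model on the dual graph $G^*$, with $\sinh2J_e\sinh2J_e^*=1$. Set:
$$
m_f=\av{\mu_o\mu_f}^*.
$$
Consider a vertex $v$ of degree $N$, and choose one of its corners as \emph{base corner}. Label the corners $0,1,\dots,N$ in cyclic order, $0$ and $N$ both being the base corner, and let $f_i$ be the face containing corner $i$. Let $e_i$ be the half-edge between corners $i-1$ and $i$, and $w_i$ the other end of the corresponding edge.

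\subsection{A quadratic identity}\label{sec:22}

\begin{lem}\label{lem:quad}
Let $u$ be a vertex of the face $o$, and let $v\neq u$. For $\eta\in\E(u,v)$, set $r_i=(-1)^{|\{l\leq i:\,e_l\in\eta\}|}$. For $\omega\in\E$, set $s_i=\mu_o\mu_{f_i}$. Then, for $0\leq i\leq j\leq k\leq N$:
$$
\sum_{\eta\in\E(u,v)}\ \sum_{\omega\in\E}x^\eta x^\omega\bigl(r_ir_js_k+r_jr_ks_i-r_ir_ks_j-s_is_js_k\bigr)=0.
$$
\end{lem}

\begin{proof}
Let $\xi=\eta\triangle\omega\in\E(u,v)$ and $\eps_l=r_ls_l$. The bracket is equal to
$$s_is_js_k(\eps_i\eps_j+\eps_j\eps_k-\eps_i\eps_k-1).$$
It is zero unless $\eps_i=-\eps_j=\eps_k$, in which case it is $-4\mu_o\mu_{f_i}\mu_{f_j}\mu_{f_k}$. The corners $i,j,k$ cut the half-edges at $v$ into three sectors. Since $\xi$ has odd degree at $v$, the condition $\eps_i=-\eps_j=\eps_k$ means that each sector contains an odd number of half-edges of $\xi$. Fix such a $\xi$, and call \emph{regions} the connected components of its complement in the sphere.

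We claim that some region contains an odd number of the four faces $o,f_i,f_j,f_k$, counted with multiplicity. Suppose that two of the three corners, bounding a sector $\Sigma$, lie in the same region. Joining them inside this region gives a Jordan curve which meets $\xi$ only at $v$. Let $D$ be the side of the curve containing $\Sigma$; the third corner is on the other side. The edges of $\xi$ in $D$ have odd degree at $v$, so that $u\in D$. Thus every simple path of $\xi$ from $u$ to $v$ arrives through $\Sigma$. Such a path exists, so at most one of the three pairs of corners lies in a common region.

If the claim were false, then exactly one pair would do so, and the third corner would lie with $o$ in another region. That region avoids the curve and has $u$ in its closure, so it is contained in $D$. This is impossible, since it contains the third corner. The claim follows.

Choose such a region, depending on $\xi$ only, and let $\gamma$ be the set of edges having exactly one side in it. Then $\gamma\in\E$ and $\gamma\subset\xi$. The involution $(\eta,\omega)\mapsto(\eta\triangle\gamma,\omega\triangle\gamma)$ preserves $\xi$ and $x^\eta x^\omega$. It flips $\mu$ inside the region, and so changes the sign of $\mu_o\mu_{f_i}\mu_{f_j}\mu_{f_k}$.
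\end{proof}

\subsection{The Ising operator}\label{sec:23}

Assume that no $m_f$ is zero. The \emph{Ising operator rooted at $o$} is defined by $(\Lambda\varphi)(v)=d_v\varphi(v)-\sum_{i=1}^Nc_{e_i}\varphi(w_i)$, where:
\begin{equation}\label{eq:Lambda}
c_e=\frac{\sinh2J_e}{m_fm_{f'}},\qquad
d_v=\frac2{m_{f_0}^2}+\sum_{i=1}^N\left(\frac{\cosh2J_{e_i}}{m_{f_{i-1}}m_{f_i}}-\frac{\av{\mu_o\mu_{f_0}\mu_{f_{i-1}}\mu_{f_i}}^*}{m_{f_0}m_{f_{i-1}}m_{f_i}}\right),
\end{equation}
and $f,f'$ are the two faces of $e$.

\begin{prop}\label{prop:harm}
Let $u$ be a vertex of $o$, and $H(v)=\av{\sigma_u\sigma_v}$. Then $(\Lambda H)(v)=0$ for every $v\neq u$, whatever the base corner at $v$. If the base corner at $u$ lies in $o$, then $(\Lambda H)(u)=2$.
\end{prop}

\begin{proof}
Let $v\neq u$, and set $b(i,j)=(Z_0m_{f_i}m_{f_j})^{-1}\sum_{\eta\in\E(u,v)}x^\eta r_ir_j$. Lemma \ref{lem:quad} for the corners $0,i-1,i$ reads:
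$$
b(0,i-1)+b(i-1,i)-b(0,i)=H(v)\,\frac{\av{\mu_o\mu_{f_0}\mu_{f_{i-1}}\mu_{f_i}}^*}{m_{f_0}m_{f_{i-1}}m_{f_i}}.
$$
We sum over $i=1,\dots,N$. The first and third terms telescope to $b(0,0)-b(0,N)=2H(v)/m_{f_0}^2$, because $r_N=-1$. Expressing $b(i-1,i)$ by \eqref{eq:flip} gives $(\Lambda H)(v)=0$.

If $v=u$ and $f_0=o$, the numerator of the last fraction in \eqref{eq:Lambda} is $\av{\mu_{f_{i-1}}\mu_{f_i}}^*$. By \eqref{eq:flip} this is $\cosh2J_{e_i}-\sinh(2J_{e_i})H(w_i)$. Thus $d_u=2+\sum_ic_{e_i}H(w_i)$.
\end{proof}

From now on, $G$ is simple, it has at least one edge, and the couplings are positive. Then $m_f>0$ and $H>0$. The face $o$ has at least two vertices, so for any $v$ we can choose $u\neq v$. The equation $(\Lambda H)(v)=0$ then shows that $d_v$ does not depend on the base corner. Thus $\Lambda H=2\delta_u$ for every vertex $u$ of $o$. Viewing $H$ as a diagonal matrix, this can be written as:
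\begin{equation}\label{eq:doob}
H\Lambda H=\Delta_\kappa+2\delta_u\delta_u^{T},\qquad\kappa_e=c_eH(v)H(w)\quad\text{for } e=vw,
\end{equation}
where $\Delta_\kappa$ is the massless Laplacian with conductances $\kappa$. In particular, $\Lambda$ is admissible.

\textsc{Example}. Take $G=K_4$, drawn as a triangle with a central vertex, and $x_e=\frac12$. Inner faces have $m_f=\frac59$, and $\av{\sigma_u\sigma_v}=\frac56$ for $u\neq v$. One finds $c_e=\frac{12}5$ on the triangle and $\frac{108}{25}$ on the spokes, $d_v=\frac{48}5$ on the triangle and $\frac{1728}{125}$ at the center.

\subsection{Twisting and the reverse construction}\label{sec:24}

Definition \ref{def:Phi} applies to $G$, with dual paths ending at $o$. Changing the path conjugates $L^f$ by a diagonal matrix of signs. An admissible operator can be written as:
\begin{equation}\label{eq:P}
L=d^{1/2}(I-P)d^{1/2},\qquad P(v,w)=\frac{c_{vw}}{\sqrt{d_vd_w}},\qquad\|P\|<1.
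\end{equation}
The matrix $P$ characterizes the gauge class of $L$. Since $\|P^f\|\leq\|P\|$, the operator $L^f$ is positive definite. By Cramer's rule,
\begin{equation}\label{eq:cramer}
R(f,u)=2\,\frac{\det L^f_{V\setminus\{u\}}}{\det L^f}.
\end{equation}
The numerator is the same for all faces $f$ around $u$, because a cycle avoiding $u$ cannot separate two of them. It follows that \eqref{eq:Phi} does not depend on the labeling. It also depends on $L$ only through its gauge class.

\begin{prop}\label{prop:reverse}
Let $L$ be admissible, and consider the Ising model with couplings $J=\Phi(L)$. Then, for every face $f$:
\begin{equation}\label{eq:m}
m_f^2=\frac{\det L}{\det L^f}.
\end{equation}
The number $a_v=R(f,v)/m_f^2$ does not depend on the face $f$ at $v$, and $\Lambda=a^{1/2}La^{1/2}$. In particular, when $u$ is a vertex of $o$:
\begin{equation}\label{eq:boundary}
\av{\sigma_u\sigma_v}=\frac{2L^{-1}(u,v)}{\sqrt{a_ua_v}}.
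\end{equation}
\end{prop}

\begin{proof}
Start from arbitrary positive couplings $J$, with Ising operator $\Lambda$. Fix a face $f$, and let $J'$ be obtained by changing the sign of $J$ along a simple dual path from $f$ to $o$. This multiplies $x^\omega$ by $\mu_o\mu_f$. If $\mu_B$ is a product of an odd number of dual spins, we thus have:
$$\av{\mu_f\mu_B}^*_{J'}=\av{\mu_o\mu_B}^*_J/m_f.$$
By \eqref{eq:Lambda}, the Ising operator of $J'$ rooted at $f$ is $m_f^2\Lambda^f$. We apply Proposition \ref{prop:harm} to it, with $u$ a vertex of $f$. Since $\av{\sigma_u\sigma_u}_{J'}=1$, this gives:
\begin{equation}\label{eq:key}
2(\Lambda^f)^{-1}(u,u)=m_f^2.
\end{equation}
Comparing \eqref{eq:Phi} and \eqref{eq:Lambda}, we deduce that $\Phi(\Lambda)=J$. Moreover, by \eqref{eq:cramer} and \eqref{eq:key}, the quantity $m_f^2\det\Lambda^f$ is the same for two faces sharing a vertex. It is therefore constant, equal to its value $\det\Lambda$ at $f=o$.

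Gauge classes form the convex open set $\N=\{P\in(0,\infty)^E:\|P\|<1\}$. Let $\Psi:(0,\infty)^E\to\N$ send $J$ to the class of $\Lambda$. The maps $\Psi$ and $\Phi$ are real analytic, and we have shown that $\Phi\circ\Psi$ is the identity. The differential of $\Psi$ is thus invertible, and its image is open. On this image $\Psi\circ\Phi$ is the identity, and by analyticity it is the identity on all of $\N$.

As a consequence, $L=D\Lambda D$ for a positive diagonal matrix $D$, where $\Lambda$ is the Ising operator of $\Phi(L)$. Equation \eqref{eq:m} follows by gauge invariance, and \eqref{eq:key} gives $a_v=D_v^{-2}$. Equation \eqref{eq:boundary} is a rewriting of $\Lambda H=2\delta_u$.
\end{proof}

\subsection{The partition function}\label{sec:25}

We need the following fact on spanning trees.

\begin{lem}\label{lem:tree}
Consider a finite connected graph, possibly with loops and multiple edges, with conductances $\kappa$. Let $\mathsf p_e$ be the probability that $e$ belongs to the $\kappa$-weighted random spanning tree. Let $u\neq u'$, and let $\theta$ be harmonic outside of $\{u,u'\}$, with $\theta(u)=0$. Then:
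$$
\sum_{e=vw}\mathsf p_e\bigl(\theta(v)+\theta(w)\bigr)-2\sum_v\theta(v)=-\theta(u').
$$
\end{lem}

\begin{proof}
Let $K$ be the Green function grounded at $u$, and $k(v)=K(v,v)$. Kirchhoff's formula states that $\mathsf p_e=\kappa_e(k(v)+k(w)-2K(v,w))$. It gives $\sum_{e\ni v}\mathsf p_e=2-(\Delta_\kappa k)(v)$ for $v\neq u$. The left-hand side is thus $-\sum_v\theta(v)(\Delta_\kappa k)(v)=-k(u')(\Delta_\kappa\theta)(u')$. This is $-\theta(u')$, since $\theta=(\Delta_\kappa\theta)(u')K(\cdot,u')$.
\end{proof}

\begin{prop}\label{prop:Z}
In the setting of Proposition \ref{prop:reverse}, and with $|f|$ the degree of the face $f$:
\begin{equation}\label{eq:Z}
Z^2=2^{|V|}\det L\ \prod_va_v\ \prod_fm_f^{|f|-2}.
\end{equation}
\end{prop}

\begin{proof}
We have $\det L\prod_va_v=\det\Lambda$. Let $Q=\det\Lambda\prod_fm_f^{|f|-2}$. By \eqref{eq:doob} and the matrix-tree theorem, for any vertex $u$ of $o$:
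\begin{equation}\label{eq:Q}
Q=2\Bigl(\sum_{T\text{ spanning tree}}\ \prod_{e\in T}\kappa_e\Bigr)\prod_vH(v)^{-2}\prod_fm_f^{|f|-2}.
\end{equation}
We prove that $Z^2=2^{|V|}Q$ by induction on the number of faces. If $G$ is a tree, then $Z=2^{|V|}\prod_e\cosh J_e$ and $Q=2\prod_e\sinh(2J_e)/x_e=2^{|V|}\prod_e\cosh^2J_e$.

Otherwise, there is an edge $\bar e=uu'$ separating $o$ from a face $\bar f\neq o$. Let $\partial$ be the derivative with respect to $J_{\bar e}$, and write:
$$
\mathsf s=\sinh2J_{\bar e},\quad\mathsf c=\cosh2J_{\bar e},\quad t=H(u'),\quad\mathsf m=m_{\bar f}=\mathsf c-\mathsf st.
$$
Since $\partial J^*_{\bar e}=-1/\mathsf s$, we have:
$$
\theta(v):=\partial\log H(v)=\frac{\av{\sigma_{u'}\sigma_v}}{\av{\sigma_u\sigma_v}}-t,\qquad
\theta^*(f):=\partial\log m_f=-\frac1{\mathsf s}\left(\frac{\av{\mu_{\bar f}\mu_f}^*}{\av{\mu_o\mu_f}^*}-\mathsf m\right).
$$
Both $u$ and $u'$ are vertices of $o$. By Proposition \ref{prop:harm} and \eqref{eq:doob}, $\Delta_\kappa\theta=2t\delta_{u'}$ outside of $u$. As $\theta(u)=0$ and $\theta(u')=(1-t^2)/t$, the effective resistance between $u$ and $u'$ is $(1-t^2)/2t^2$. Since $\kappa_{\bar e}=\mathsf st/\mathsf m$, we get $\mathsf p_{\bar e}=\mathsf s(1-t^2)/(2t\mathsf m)$.

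Next, we apply Proposition \ref{prop:harm} to the dual graph, rooted at its face $u$, of which $o$ and $\bar f$ are vertices. It shows that $\theta^*$ is harmonic outside of $\{o,\bar f\}$ for the conductances
$$\frac{\sinh(2J_e^*)\,m_fm_{f'}}{H(v)H(w)}=\frac1{\kappa_e}.$$
For these conductances, the edge probabilities of the spanning tree of $G^*$ are $1-\mathsf p_e$. Differentiating \eqref{eq:Q} and using Lemma \ref{lem:tree} in $G$ and in $G^*$ yields:
\begin{align*}
\partial\log Q&=\frac{2\mathsf c}{\mathsf s}\mathsf p_{\bar e}+\Bigl[\sum_e\mathsf p_e(\theta(v)+\theta(w))-2\sum_v\theta(v)\Bigr]\\
&\qquad\quad+\Bigl[\sum_e(1-\mathsf p_e)(\theta^*(f)+\theta^*(f'))-2\sum_f\theta^*(f)\Bigr]\\
&=\frac{\mathsf c(1-t^2)}{t\mathsf m}-\frac{1-t^2}t+\frac{1-\mathsf m^2}{\mathsf{sm}}
=\frac{\mathsf c^2-\mathsf s^2t^2-\mathsf m^2}{\mathsf{sm}}=2t=\partial\log Z^2.
\end{align*}
The ratio $Z^2/Q$ is therefore independent of $J_{\bar e}$. When $J_{\bar e}\to0$, we have $\kappa_{\bar e}\to0$ and $m_{\bar f}\to1$. Thus $Z$ and the expression \eqref{eq:Q} converge to those of the connected graph $G\setminus\{\bar e\}$, which has one face fewer.
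\end{proof}

\textsc{Example}. For $K_4$ with $x_e=\frac12$, one has $Z=64$ and $\det\Lambda=\frac{186624}{125}$, and indeed $64^2=2^4\cdot\frac{186624}{125}\cdot(\frac59)^3$. Changing the sign of one edge of the triangle multiplies the determinant by $\frac{81}{25}$, in agreement with \eqref{eq:m}.

\section{Proofs of the main results}\label{sec:3}

In Sections \ref{sec:31} and \ref{sec:32}, $G$ is a periodic tiling and $L$ is a periodic admissible operator, not necessarily a Laplacian. We write $L$ as in \eqref{eq:P}, and set $\rho=\|P\|<1$ and $J=\Phi(L)$. The letters $c,C$ denote positive constants depending on $G$ and $L$ only, and $\dist$ is the graph distance.

\subsection{Infinite volume limit}\label{sec:31}

A \emph{domain} is a finite, connected, induced subgraph $S$ of $G$ which contains everything surrounded by its cycles. Its bounded faces are faces of $G$. We root $S$ at its outer face $o$, and identify all other faces of $G$ with $o$. Connected components of the intersection of two domains are domains. Adding to the ball of radius $n$ around $u$ the contents of its bounded faces gives a domain, denoted $B_n(u)$.

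Let $L_S$ be the principal submatrix of $L$ indexed by $S$, and $J^S=\Phi(L_S)$, extended by $0$ outside of $S$. Quantities attached to $L_S$ and $J^S$ carry an index $S$. Up to conjugation by signs, $(L_S)^f$ is the restriction of $L^f$ to $S$, so that:
$$
R_S(f,u)=\sup\left\{\frac{2\varphi(u)^2}{(\varphi,L^f\varphi)}:\ \varphi\neq0\text{ supported in }S\right\}.
$$
It follows that $R_S(f,u)\geq2/d_u$, and that $R_S(f,u)$ increases with $S$ and tends to $R(f,u)$ as $S$ increases to $G$. Hence \eqref{eq:Phi} is independent of the labeling on $G$ as well, and:
\begin{equation}\label{eq:mono}
J^S\text{ increases with }S,\qquad\lim_{S\uparrow G}J_e^S=J_e,\qquad c\leq J^S_e\leq C\ \text{ for every edge $e$ of }S.
\end{equation}
Let $\av{\cdot}_S^+$ be the dual model of $(S,J^S)$, with $\mu_o=1$. It is an Ising model on $G^*$ with $+$ boundary conditions, whose couplings are at least $J^*$. Let $\av{\cdot}^+$ be the plus state of $(G^*,J^*)$.

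A closed walk $\gamma$ has a marked starting vertex. We denote its length by $|\gamma|$, and the product of the entries of $P$ along it by $P(\gamma)$. It is \emph{$f$-odd} if its winding number around $f$ is odd.

\begin{lem}\label{lem:limit}
As $S\uparrow G$, the measures $\av{\cdot}_S$ converge to the free state $\av{\cdot}_J$, and the measures $\av{\cdot}_S^+$ converge to $\av{\cdot}^+$. Moreover:
\begin{equation}\label{eq:loops}
m_f^S=\exp\Bigl(-\sum_{\gamma\subset S,\ f\text{-odd}}\frac{P(\gamma)}{|\gamma|}\Bigr),\qquad
\av{\mu_f}^+=\exp\Bigl(-\sum_{\gamma\ f\text{-odd}}\frac{P(\gamma)}{|\gamma|}\Bigr)\geq c,
\end{equation}
and the walks of length $k$ contribute at most $Ck\rho^k$ to these sums.
\end{lem}

\begin{proof}
Let $T\subset S$ be domains. By \eqref{eq:mono} and Griffiths' inequality, a spin correlation of $(S,J^S)$ lies between that of $(T,J^S)$ and that of the free state. We let $S\uparrow G$, and then $T\uparrow G$. The dual statement is proved in the same way, with reversed inequalities.

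By \eqref{eq:m}, we have $-2\log m_f^S=\sum_{k\geq1}\frac1k\bigl(\operatorname{Tr}P_S^k-\operatorname{Tr}(P_S^f)^k\bigr)$, which is the first formula. The second follows by monotone convergence.

Fix a point of $f$ and a geodesic ray from it. A closed walk of length $k$ is contained in a hyperbolic ball of radius $Ck$. If it is $f$-odd, this ball contains the chosen point, and the walk meets the initial segment of length $2Ck$ of the ray. It therefore visits a fixed set $U_k$ of at most $C'k$ vertices. Each such walk is one of the at most $k$ cyclic shifts of a walk starting in $U_k$. Their total contribution is thus at most $\sum_{v\in U_k}P^k(v,v)\leq C'k\rho^k$.
\end{proof}

In particular, $m_f^S$ and $a_v^S$ lie between two positive constants, uniformly in $S$.

\begin{lem}\label{lem:mix}
Let $S$ be a domain, $f$ a face at a vertex $u$, and $\mu_B$ a product of one or three dual spins on faces at a vertex $v$. Then:
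$$
\bigl|\av{\mu_f\mu_B}_S^+-\av{\mu_f}_S^+\av{\mu_B}_S^+\bigr|\leq Ce^{-c\dist(u,v)}.
$$
\end{lem}

\begin{proof}
The functions $\sum_{f'\in B}\mu_{f'}\pm\mu_B$ are increasing. By the FKG inequality, it is thus enough to bound from above the covariance of $\mu_f$ and of a single spin $\mu_{f'}$. We may assume that $f$ and $f'$ are bounded faces of $S$, and that $\dist(u,v)$ is large. Choose $n\geq c\dist(u,v)$ such that $f'$ is a bounded face of $B_n(v)$ and $f$ is not. Let $T$ be the component of $S\cap B_n(v)$ containing the boundary of $f'$. By \eqref{eq:mono} and Griffiths' inequality, $\av{\mu_{f'}\,|\,\mu_f=1}_S^+\leq m_{f'}^T$. The covariance is therefore at most:
$$
2(m_{f'}^T-m_{f'}^S)\leq2\log\bigl(m_{f'}^T/m_{f'}^S\bigr).
$$
By \eqref{eq:loops}, this logarithm is a sum over the $f'$-odd walks of $S$ which are not contained in $T$. An $f'$-odd walk of $S\cap B_n(v)$ contains a cycle surrounding $f'$, so that its component is $T$. The remaining walks surround $f'$ and leave $B_n(v)$, hence have length at least $cn$. We conclude with the last statement of Lemma \ref{lem:limit}.
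\end{proof}

\subsection{The two-point function}\label{sec:32}

Equation \eqref{eq:boundary} requires one of the two spins to be on the root face. To handle two spins in the bulk, we move the root next to one of them. By Lemma \ref{lem:mix}, this changes the Ising operator by an exponentially decaying perturbation.

\begin{prop}\label{prop:two}
For all vertices $u,v$, one has $c\,L^{-1}(u,v)\leq\av{\sigma_u\sigma_v}_J\leq C\,L^{-1}(u,v)$.
\end{prop}

\begin{proof}
Fix $u$ and a face $f$ at $u$. Let $S=B_n(u)$, with $n$ large. Let $\Lambda$ and $\Lambda'$ be the Ising operators of $(S,J^S)$ rooted at $o$ and at $f$ respectively.

\underline{Step 1: comparison of the operators}. By \eqref{eq:Lambda}, the coefficients of $(m_f^S)^2\Lambda'$ are obtained from those of $\Lambda$ by replacing each $\av{\mu_B}_S^+$ with $\av{\mu_f\mu_B}_S^+/\av{\mu_f}_S^+$. All denominators are bounded below, by \eqref{eq:loops} and Griffiths' inequality. For both operators, the coefficients $c_e$ thus lie between two positive constants, and the coefficients $d_v$ are bounded above. The latter are also bounded below, since positive definiteness gives $d_vd_w>c_{vw}^2$. Let $\pi(v,w)$ and $\pi'(v,w)$ be the ratios $c_{vw}/d_v$ for $\Lambda$ and $\Lambda'$. By Lemma \ref{lem:mix}:
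$$
\left|\log\frac{\pi'(v,w)}{\pi(v,w)}\right|\leq\eps(v):=Ce^{-c\dist(u,v)}.
$$
Set $h(v)=\Lambda^{-1}(v,u)/\Lambda^{-1}(u,u)$ and $\tau(v)=\av{\sigma_u\sigma_v}_S$, and recall that $\Lambda'\tau=2\delta_u$. Both operators being admissible, we have:
$$
h(v)=\sum_\gamma\pi(\gamma),\qquad\tau(v)=\sum_\gamma\pi'(\gamma),
$$
where the sums are over walks of $S$ from $v$, stopped at their first visit to $u$. Let $X$ be the Markov chain with transition probabilities $\pi(v,w)h(w)/h(v)$, stopped at the hitting time $\zeta$ of $u$. Then:
\begin{equation}\label{eq:FK}
\frac{\tau(v)}{h(v)}=\mathbb E_v\Bigl[\prod_{k<\zeta}\frac{\pi'(X_k,X_{k+1})}{\pi(X_k,X_{k+1})}\Bigr].
\end{equation}

\underline{Step 2: time spent near $u$}. A geodesic of $G$ from $u$ to a vertex $v$ of $S$ is contained in $S$. Indeed, if it leaves the ball of radius $n$, it remains in the face of this ball containing $v$, which is bounded. Hence $h(v)\geq e^{-C\dist(u,v)}$. Since $\Lambda$ is gauge equivalent to $L_S$, walks of length $k$ from $v$ to $u$ have total $\pi$-weight at most $C\rho^k$. Therefore:
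$$
\mathbb P_v(\zeta\geq k)\leq\min\bigl(1,\,C\rho^ke^{C\dist(u,v)}\bigr),\qquad\text{and}\qquad\mathbb E_v[\zeta]\leq C\dist(u,v).
$$
By the strong Markov property, the expected time spent before $\zeta$ within distance $j$ of $u$ is at most $Cj$, for every starting point. So, for every $r\geq0$ and every $v$:
\begin{equation}\label{eq:occ}
\mathbb E_v\Bigl[\sum_{k<\zeta}\eps(X_k)\mathbf 1_{\dist(u,X_k)>r}\Bigr]\leq C\sum_{j>r}je^{-cj}.
\end{equation}

\underline{Step 3: conclusion}. Jensen's inequality in \eqref{eq:FK}, together with \eqref{eq:occ} for $r=0$, gives $\tau\geq ch$.

For the upper bound we use Khas'minskii's argument. Let $\alpha(v)=(e^{\eps(v)}-1)\mathbf 1_{\dist(u,v)>r}$. By \eqref{eq:occ} we can fix $r$, independently of $u$ and $n$, so that $\mathbb E_v[\sum_{k<\zeta}\alpha(X_k)]\leq\frac12$ for all $v$. Expanding the product and using the Markov property gives:
$$\mathbb E_v\Bigl[\prod_{k<\zeta}(1+\alpha(X_k))\Bigr]\leq\sum_{j\geq0}2^{-j}=2.$$
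On the ball of radius $r$ around $u$, we have $\tau\leq1\leq e^{Cr}h$. Summing over walks $\gamma$ from $v$ stopped on reaching this ball, and denoting their last vertex by $\gamma_+$, we obtain:
$$
\tau(v)=\sum_\gamma\pi'(\gamma)\tau(\gamma_+)\leq e^{Cr}\sum_\gamma\pi'(\gamma)h(\gamma_+)\leq2e^{Cr}h(v).
$$
Finally, $\Lambda=a^{1/2}L_Sa^{1/2}$, where the numbers $a_v=a_v^S$ and $L_S^{-1}(u,u)$ lie between positive constants. Thus $h(v)$ is comparable to $L_S^{-1}(u,v)$. We let $n\to\infty$ and use Lemma \ref{lem:limit}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:periodic} and \ref{thm:main}}\label{sec:33}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Gauge classes of periodic admissible operators form the open set $\N=\{P\in(0,\infty)^{E/\Gamma}:\|P\|<1\}$, and $\Phi:\N\to(0,\infty)^{E/\Gamma}$ is continuous.

Any $P\in(0,\infty)^{E/\Gamma}$ acts on periodic functions as a finite, irreducible, non-negative matrix. Let $r(P)$ be its Perron eigenvalue and $h>0$ the corresponding eigenfunction. The operator $h(I-P)h$ has row sums $(1-r(P))h^2$. Conversely, a Laplacian satisfies $Pd^{1/2}\leq d^{1/2}$, with equality if and only if it is massless. The classes of massive and massless Laplacians are therefore:
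$$\N_+=\{r(P)<1\}\quad\text{and}\quad\N_0=\{r(P)=1\}.$$
By non-amenability, both are contained in $\N$. Let $\mathcal S$ be the set of subcritical couplings. Since $\sum_vP^k(u,v)$ is comparable to $r(P)^k$, Proposition \ref{prop:two} shows that, for $P\in\N$:
\begin{equation}\label{eq:iff}
\Phi(P)\in\mathcal S\quad\Longleftrightarrow\quad P\in\N_+.
\end{equation}

\underline{$\Phi$ is injective and open}. By Proposition \ref{prop:reverse}, $P(v,w)$ is the ratio $c_{vw}/\sqrt{d_vd_w}$ for the Ising operator of $(S,J^S)$. As $S\uparrow G$, the coefficients \eqref{eq:Lambda} of this operator converge to positive limits, which by Lemma \ref{lem:limit} depend only on $J$ and on the plus state of $J^*$. Thus $J$ determines $P$. By invariance of domain, $\Phi$ is an open map.

\underline{Limits of couplings}. We claim that, if $P_n\in\N_+$ and $\Phi(P_n)\to J\in(0,\infty)^{E/\Gamma}$, then $J\in\Phi(\N_+\cup\N_0)$. For two faces sharing an edge $e$, Griffiths' inequalities give $m_f\geq m_{f'}\tanh J_e^*$. They also show that the four-spin correlations in \eqref{eq:Lambda} are non-negative, so that:
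$$d_v\leq\Bigl(2+\sum_{e\ni v}\cosh2J_e\Bigr)\max_{f\ni v}m_f^{-2}.$$
Letting $S\uparrow G$ as above, we see that the entries of $P$ are bounded below as long as $\Phi(P)$ stays in a compact set. They are at most $1$, so a subsequence of $(P_n)$ converges to some $P\in(0,\infty)^{E/\Gamma}$, with $r(P)\leq1$. Then $P\in\N$, and $\Phi(P)=J$ by continuity.

\underline{Subcritical couplings}. By \eqref{eq:iff} and the last two points, $\Phi(\N_+)$ is non-empty, open and closed in $\mathcal S$. The set $\mathcal S$ is connected, since it is stable under decreasing the couplings. Thus $\mathcal S=\Phi(\N_+)$, and in particular $\mathcal S$ is open.

\underline{Critical couplings}. A critical $J$ is a limit of points of $\mathcal S$, and it is not in $\mathcal S$ because $\mathcal S$ is open. Hence $J\in\Phi(\N_0)$. Conversely, let $J=\Phi(P)$ with $P\in\N_0$. By \eqref{eq:iff} and monotonicity, $tJ\notin\mathcal S$ for $t\geq1$. If $t<1$, then $tJ\leq\Phi(sP)$ for $s<1$ close enough to $1$, and $sP\in\N_+$. Thus $tJ\in\mathcal S$, and $J$ is critical.

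If $L$ and $DLD$ are both massless, then $D$ is periodic and harmonic, hence constant. The estimate on the two-point function is Proposition \ref{prop:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The operator $L=q-A$ is a massless Laplacian. By symmetry, $\Phi(L)$ is constant, with $\sinh2J_e=R(q)$. It is critical by Theorem \ref{thm:periodic}.

The wired effective resistance between the lifts $u_+,u_-$ of $u$ is the supremum, over finitely supported functions $\psi$ on the double cover, of $(\psi(u_+)-\psi(u_-))^2$ divided by the Dirichlet energy of $\psi$. The part of $\psi$ which is even under the exchange of sheets only adds to the energy. For odd $\psi$, with restriction $\varphi$ to one sheet, the ratio is $4\varphi(u)^2/\bigl(2(\varphi,L^f\varphi)\bigr)$. Its supremum is $R(q)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:solution}}\label{sec:34}

Let $G$ be the tiling $\{p,q\}$, and $L=\lambda-A$ with $\lambda>\|A\|$, so that $P=A/\lambda$. The couplings $\Phi(L)$ are constant, equal to $\beta=\beta(\lambda)$. By the spectral theorem, $R$ is analytic and strictly decreasing, and $R(\lambda)\sim2/\lambda$ at infinity. This gives the bijection, and $\beta_2>\beta(q)=\beta_c$ since $\|A\|<q$. Point 1 is Proposition \ref{prop:two}, and Point 2 is Equation \eqref{eq:loops}.

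\underline{Free energy}. We cannot divide the logarithm of \eqref{eq:Z} by the volume, since the boundary would contribute. We differentiate it with respect to a single coefficient instead. Write $\Gr=L^{-1}$ and $\Gr^f=(L^f)^{-1}$, and similarly in a domain $S$. Fix a vertex $z$, and let $\partial_z$ be the derivative with respect to the diagonal coefficient $d_z$ of $L_S$. Since \eqref{eq:Z} holds for all admissible operators, and since $m_o=1$:
\begin{equation}\label{eq:dZ}
2\sum_{e=vw}\av{\sigma_v\sigma_w}_S\,\partial_zJ_e^S=\Gr_S(z,z)+\sum_v\partial_z\log a_v^S+(p-2)\sum_f\partial_z\log m_f^S.
\end{equation}
Each derivative in \eqref{eq:dZ} is a combination, with bounded coefficients, of a bounded number of neighboring terms of the following two kinds:
$$
\partial_z\log R_S(f,v)=-\frac{\Gr_S^f(v,z)^2}{\Gr_S^f(v,v)},\qquad
\partial_z\log m_f^S=\frac12\bigl(\Gr_S(z,z)-\Gr_S^f(z,z)\bigr).
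$$
As $S\uparrow G$, these converge to the same expressions without the index $S$. The sums over $z$ of the limits are $(\log R)'(\lambda)$ and $(\log m)'(\lambda)=\sum_kW_k\lambda^{-k-1}$ respectively. The latter is finite by Lemma \ref{lem:limit}.

The symmetry group of the tiling is discrete, and transitive on vertices, on edges and on faces. The mass transport principle \cite[Chapter 8]{LP} states that an invariant function $b(z,y)$, which is non-negative or absolutely summable, satisfies:
$$
\sum_yb(z,y)=\nu\sum_zb(z,y),
$$
where $\nu=1$, $\frac q2$ or $\frac qp$ when $y$ ranges over vertices, edges or faces respectively.

Expanding in walks shows that terms of the first kind are bounded in absolute value by $\lambda\Gr(v,z)^2$, which is summable in $v$. Terms of the second kind are non-negative and bounded by their limits, which are summable in $f$ by mass transport. We can therefore let $S\uparrow G$ in \eqref{eq:dZ}, by dominated convergence and Lemma \ref{lem:limit}. Applying mass transport to each sum gives:
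$$
q\av{\sigma_u\sigma_{u'}}_\beta\,\beta'(\lambda)=\Gr(z,z)+\bigl(\log R-2\log m\bigr)'(\lambda)+(p-2)\frac qp(\log m)'(\lambda).
$$
This says that the two sides of Point 3 have the same derivative in $\lambda$. Both tend to $\log2$ when $\lambda\to\infty$, so they are equal.

\underline{Range of validity}. Let $\tau_\beta(v,w)=\av{\sigma_v\sigma_w}_\beta$. By Point 1, $\tau_\beta$ is bounded on $\ell^2(V)$ for $\beta<\beta_2$. By monotonicity, it remains to show that if $\beta_2$ is finite, then $\tau=\tau_{\beta_2}$ is unbounded.

We have $\F\geq\log2$, and $[\log(\lambda-A)](u,u)\leq\log\lambda$ by Jensen's inequality. Since $\frac q2-\frac qp-1>0$, Point 3 shows that $m(\lambda)\geq m_0>0$ for all $\lambda\in(\|A\|,q]$. Hence
$$a_v^S\leq K:=m_0^{-2}\sinh2\beta_2$$
for all such $\lambda$ and all domains $S$. Let $y$ be a vertex of the outer face of $S$. We use the Schur complement formula and Equation \eqref{eq:boundary}, which also holds when $S$ is a single vertex, to obtain:
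$$
\Gr_S(v,w)-\Gr_{S\setminus\{y\}}(v,w)=\frac{\Gr_S(v,y)\Gr_S(y,w)}{\Gr_S(y,y)}\leq\frac K2\,\tau(v,y)\tau(y,w).
$$
Here Green functions are extended by zero. The components of $S\setminus\{y\}$ are domains, so we can remove all vertices in this way, one at a time. Summing and letting $S\uparrow G$ yields:
$$\Gr(v,w)\leq\frac K2\sum_y\tau(v,y)\tau(y,w).$$
It follows that $(\lambda-\|A\|)^{-1}=\|\Gr\|\leq\frac K2\|\tau\|^2$. Letting $\lambda$ decrease to $\|A\|$ shows that $\tau$ is unbounded, and ends the proof of Theorem \ref{thm:solution}. \qed

\appendix
\section{Comparison with series expansions}\label{app}

The following computations are consistency checks, and are not used in the proofs. Write $\lambda=w^{-1}+(q-1)w$, with $w$ the smaller root. Then $(\lambda-A^f)^{-1}$ is $\frac w{1-w^2}$ times the generating function of signed non-backtracking walks. Keep only the trivial walk and the walks which go to a face, turn once around it and return, counting the connecting paths as on a tree. This gives the approximation:
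$$
R(\lambda)\approx\frac{2w}{1-w^2}\left(1+2(q-2)\,w^p\,\frac{1+w^2}{1-(q-1)w^2}\right).
$$
For $\lambda=q$ one has $w=\frac1{q-1}$, and Theorem \ref{thm:main} becomes:
$$
\tanh\beta_c\approx\frac1{q-1}+\frac{2q(q-2)}{(q-1)^{p+2}}.
$$

\textsc{Example}. The tiling $\{8,8\}$ is the Cayley graph of the fundamental group of the closed orientable surface of genus two. The Bethe value is $0.14285714286$, and the above approximation gives $0.14285748271$. From the susceptibility series, Breuckmann, Placke and Roy \cite[Table II]{BPR} estimate $\tanh\beta_c$ to be $0.142857482725\pm7\cdot10^{-12}$.

\textsc{Example}. On the tiling $\{5,5\}$, counting non-backtracking cycles with odd winding around a face gives $m=1-2w^5-10w^8-48w^{10}-60w^{11}+\cdots$. With $x=\tanh\beta=e^{-2\beta^*}$, the equation $\sinh2\beta=R(\lambda)$ gives $w=x-6x^6+O(x^8)$. Point 2 of Theorem \ref{thm:solution} then yields the spontaneous magnetization:
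$$
1-2x^5-10x^8+12x^{10}-60x^{11}+\cdots,
$$
in agreement with the low temperature series \cite[Equation (11)]{BPR}.

\begin{thebibliography}{KGUN08}
\small

\bibitem[ABF87]{ABF} M. Aizenman, D. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem[ADTW19]{ADTW} M. Aizenman, H. Duminil-Copin, V. Tassion and S. Warzel. Emergent planarity in two-dimensional Ising models with finite-range interactions. \emph{Invent. Math.} 216, 2019.

\bibitem[BDC12]{BDC} V. Beffara and H. Duminil-Copin. Smirnov's fermionic observable away from criticality. \emph{Ann. Probab.} 40, 2012.

\bibitem[BdTR19]{BdTR} C. Boutillier, B. de Tili\`ere and K. Raschel. The $Z$-invariant Ising model via dimers. \emph{Probab. Theory Related Fields} 174, 2019.

\bibitem[BPR20]{BPR} N. P. Breuckmann, B. Placke and A. Roy. Critical properties of the Ising model in hyperbolic space. \emph{Phys. Rev. E} 101, 022124, 2020. arXiv:1909.12107.

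\bibitem[CDC13]{CDC} D. Cimasoni and H. Duminil-Copin. The critical temperature for the Ising model on planar doubly periodic graphs. \emph{Electron. J. Probab.} 18, 2013.

\bibitem[dT12]{dT12} B. de Tili\`ere. Principal minors Pfaffian half-tree theorem. arXiv:1207.2759.

\bibitem[dT13]{dT16} B. de Tili\`ere. Critical Ising model and spanning trees partition functions. arXiv:1312.7026.

\bibitem[dT18]{dT21} B. de Tili\`ere. The $Z$-Dirac and massive Laplacian operators in the $Z$-invariant Ising model. arXiv:1801.00207.

\bibitem[DCT16]{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016. Correction: 359, 2018.

\bibitem[For93]{Forman} R. Forman. Determinants of Laplacians on graphs. \emph{Topology} 32, 1993.

\bibitem[FV17]{FV} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

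\bibitem[GBK78]{GBK} J. Groeneveld, R. J. Boel and P. W. Kasteleyn. Correlation-function identities for general planar Ising systems. \emph{Physica A} 93, 1978.

\bibitem[HJL02]{HJL} O. H\"aggstr\"om, J. Jonasson and R. Lyons. Explicit isoperimetric constants and phase transitions in the random-cluster model. \emph{Ann. Probab.} 30, 2002.

\bibitem[Hut20]{Hutchcroft} T. Hutchcroft. Continuity of the Ising phase transition on nonamenable groups. arXiv:2007.15625.

\bibitem[KC71]{KC} L. P. Kadanoff and H. Ceva. Determination of an operator algebra for the two-dimensional Ising model. \emph{Phys. Rev. B} 3, 1971.

\bibitem[Ken11]{Kenyon} R. Kenyon. Spanning forests and the vector bundle Laplacian. \emph{Ann. Probab.} 39, 2011.

\bibitem[KW17]{KW} R. Kenyon and D. B. Wilson. The Green's function on the double cover of the grid and application to the uniform spanning tree trunk. arXiv:1708.05381.

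\bibitem[KGUN08]{KGUN} R. Krcmar, A. Gendiar, K. Ueda and T. Nishino. Ising model on a hyperbolic lattice studied by the corner transfer matrix renormalization group method. \emph{J. Phys. A} 41, 125001, 2008.

\bibitem[Law14]{Lawler} G. F. Lawler. The probability that planar loop-erased random walk uses a given edge. \emph{Electron. Commun. Probab.} 19, 2014.

\bibitem[Li12]{Li} Z. Li. Critical temperature of periodic Ising models. \emph{Comm. Math. Phys.} 315, 2012.

\bibitem[LRR77]{LRR} F. Lund, M. Rasetti and T. Regge. Dimer and Ising models on the Lobachevskii plane. \emph{Theoret. and Math. Phys.} 33, 1977.

\bibitem[LP16]{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[Ons44]{Onsager} L. Onsager. Crystal statistics I. \emph{Phys. Rev.} 65, 1944.

\bibitem[Per80]{Perk} J. H. H. Perk. Quadratic identities for Ising model correlations. \emph{Phys. Lett. A} 79, 1980.

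\bibitem[RNO92]{RNO} R. Rietman, B. Nienhuis and J. Oitmaa. The Ising model on hyperlattices. \emph{J. Phys. A} 25, 1992.

\bibitem[SMJ79]{SMJ} M. Sato, T. Miwa and M. Jimbo. Holonomic quantum fields IV. \emph{Publ. RIMS} 15, 1979.

\bibitem[SS90]{SS} C. M. Series and Ya. G. Sinai. Ising models on the Lobachevsky plane. \emph{Comm. Math. Phys.} 128, 1990.

\bibitem[Wu00]{Wu} C. C. Wu. Ising models on hyperbolic graphs II. \emph{J. Stat. Phys.} 100, 2000.

\bibitem[Yan52]{Yang} C. N. Yang. The spontaneous magnetization of a two-dimensional Ising model. \emph{Phys. Rev.} 85, 1952.

\end{thebibliography}

\end{document}
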